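# Hyperplane tessellations of arbitrary sets: matching upper and lower bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every subset $T$ of the sphere we determine, up to absolute constants, how many Gaussian hyperplanes are needed (i) to encode all distances in $T$ with additive error $\delta$, and (ii) to cut $T$ into cells of diameter $\delta$. The second number is the sample complexity of uniform one-bit compressed sensing on $T$. In terms of the Gaussian width, $w(T)^2/\delta^3$ hyperplanes always suffice for (i). The previous exponent was $4$. We show that in the worst case no map into the Hamming cube does better, which settles the Plan–Vershynin conjecture in its original form. The main new tool is a perceptron capacity theorem for arbitrary, non-convex sets of weights.

## 1. Introduction

Let $T\subset S^{n-1}$ be a nonempty Borel set and let $g_1,\dots,g_m$ be independent standard Gaussian vectors. Put
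$$d_m(x,y)=\frac1m\#\{i:\operatorname{sign}\langle g_i,x\rangle\ne\operatorname{sign}\langle g_i,y\rangle\},$$
with $\operatorname{sign}0=1$. The mean of $d_m(x,y)$ is $d(x,y)=\angle(x,y)/\pi$, which lies between $|x-y|/\pi$ and $|x-y|/2$. A *cell* is the set of points of $T$ with a given sign vector. There are two basic questions.

1. For which $m$ is the tessellation *$\delta$-uniform*, that is, $D_m(T):=\sup_{x,y\in T}|d_m(x,y)-d(x,y)|\le\delta$?
2. For which $m$ do all cells have Euclidean diameter at most $\delta$?

Up to a factor $2$, the largest cell diameter is the best possible uniform error in recovering $x\in T$ from its signs.

Write $w(A)=\mathbb E\sup_{x\in A}\langle g,x\rangle$ for the Gaussian width. Let $N(A,r)$ be the least number of closed balls $B(v,r)$, $v\in A$, that cover $A$, and let
$$w(A,r)=\sup_{v\in A}w(A\cap B(v,r)).$$
A set is *$r$-separated* if its distinct points are at distance more than $r$. The letters $c,C$ denote positive absolute constants, and $\asymp$ denotes equivalence up to such constants.

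### Previous results

Plan and Vershynin [PV] proved that $m\ge C\delta^{-6}(1+w(T)^2)$ suffices in Question 1. Let $m(T,\delta)$ be the least size of a $\delta$-uniform tessellation by arbitrary hyperplanes. They conjectured that
$$c\,(1+w(T)^2)\le\sup_\delta\delta^2m(T,\delta)\le C\,(1+w(T)^2).\tag{1}$$
(Their width $\mathbb E\sup_T|\langle g,x\rangle|$ is equivalent to $1+w(T)$.)

Oymak and Recht [OR] lowered the exponent from $6$ to $4$. They also gave the sufficient condition
$$m\ge C\big(\delta^{-2}\log N(T,\theta)+\delta^{-3}w((T-T)\cap B(0,\theta))^2\big),\qquad\theta=c\delta/\sqrt{\log(e/\delta)}.$$
For Question 2 they proved the same with $\delta^{-1}$ in place of $\delta^{-2}$. Dirksen and Mendelson [DM] obtained bounds of the latter kind for non-Gaussian affine hyperplanes.

The known lower bounds concern particular sets, or one term of these conditions.

- Dirksen, Mendelson and Stollenwerk [DMS] showed that the $\delta^{-3}$ term is necessary in Question 1 for convex bodies and randomly shifted Gaussian hyperplanes.
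- Dirksen and Strachan [DS] constructed a subset of the sphere that needs order $\delta^{-3}w(T)^2$ Gaussian hyperplanes. This refutes the Gaussian version of (1), but not (1) itself.
- For Question 2 and $s$-sparse vectors, order $(s/\delta)\log(en/(s\delta))$ suffices [JLBB, OR], and order $s/\delta+s\log(n/s)$ is necessary [JLBB, ABK].
- For approximately sparse vectors, Chen, Mazumdar and Yuan [CMY] proved lower bounds for Question 2 that are sharp up to logarithmic factors.

### New results

Let $(Y_x)$ be Lévy's Brownian motion on the sphere: a centred Gaussian process with $\mathbb E(Y_x-Y_y)^2=d(x,y)$. It is obtained by integrating white noise over hemispheres, and was brought into this subject by Bilyk and Lacey [BL]. Define
$$L(T,\delta)=\sup\Big\{\mathbb E\max_{x\in S}Y_x:\ S\subset T\text{ is }\delta\text{-separated}\Big\},\qquad
\Lambda(T,\delta)=\frac{L(T,\delta)^2}{\delta^2}+\frac{w(T,\delta)^2}{\delta^3}.$$

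**Theorem 1 (uniform tessellations).** Let $0<\delta<1$.

(a) If $m\ge C\Lambda(T,\delta)$, then $\mathbb P(D_m(T)>\delta)\le2\exp\big(-cm\delta^2/(\delta+\operatorname{diam}T)\big)$.

(b) Suppose $T$ lies in the closed hemisphere centred at one of its points, and $\delta\le c\operatorname{diam}T$. If $\mathbb P(D_m(T)\le\delta)\ge0.99$, then $m\ge c\Lambda(T,\delta)$.

In the range of (b) we have $L(T,\delta)^2\ge c\operatorname{diam}T$, so the failure probability in (a) is below $0.01$. Thus the two parts match.

The hemisphere condition is only a normalization. Replacing a point $x$ by $-x$ leaves $|d_m-d|$ unchanged, apart from ties $\langle g_i,x\rangle=0$. Our proofs work however ties are broken.

For Question 2, put
$$\kappa(A,r)=1+\log N(A,r)+\frac{w(A,r)^2}{r^2},\qquad\kappa(\emptyset,r)=0,$$
$$T^{(r)}=\{x\in T:\ r<|x-y|\le2r\text{ for some }y\in T\},\qquad M(T,\delta)=\sup_{r\ge\delta}\frac{\kappa(T^{(r)},r)}{r}.$$

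**Theorem 2 (cells).** Let $\delta>0$.

(a) If $m\ge CM(T,\delta)$, then with probability at least $1-0.01e^{-cm\delta}$,
$$c|x-y|\le d_m(x,y)\le C|x-y|\quad\text{for all }x,y\in T\text{ with }|x-y|>\delta.$$
In particular, all cells have diameter at most $\delta$.

(b) If $1\le m\le cM(T,2\delta)$, then with probability at least $0.99$ some cell has diameter greater than $\delta$.

(c) If $T$ is connected and $\delta\le\operatorname{diam}(T)/5$, then
$$M(T,\delta)\asymp M(T,2\delta)\asymp\frac{\log N(T,\delta)}{\delta}+\frac{w(T,\delta)^2}{\delta^3}.$$

Above this threshold, minimizing the Hamming distance recovers every $x\in T$ to accuracy $\delta$, even after $c\delta m$ adversarial bit flips. Below it, no decoder achieves accuracy $\delta/2$, even without noise.

For the standard signal sets and $\delta\le c$, the thresholds are as follows.

| $T$ | Necessary and sufficient number of Gaussian measurements |
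|---|---|
| $s$-sparse unit vectors, $2\le s\le n$ | $\asymp\dfrac s\delta\log\dfrac{en}{s\delta}$ |
| unit vectors of $\ell_1$-norm at most $\sqrt s$, $4\le s\le n\delta^2$ | $\asymp\dfrac s{\delta^3}\log\dfrac{en\delta^2}{s}$ |

Next we allow arbitrary encodings. Let $m_*(T,\delta)$ be the least $m\ge1$ for which some map $f:T\to\{0,1\}^m$ satisfies $\big|\frac1m\|f(x)-f(y)\|_1-d(x,y)\big|\le\delta$ for all $x,y\in T$.

**Theorem 3 (the optimal exponent is 3).**

(a) Always $\Lambda(T,\delta)\le Cw(T)^2/\delta^3$. Hence $m\ge Cw(T)^2/\delta^3$ implies $\mathbb P(D_m(T)>\delta)\le2e^{-cm\delta^2}$.

(b) For all $\delta\le c$ and $W\ge1$ there is a set $T$ with $w(T)\le W$ and $m_*(T,\delta)\ge cW^2/\delta^3$.

(c) For all $\delta\le c$ and $W^2\ge C\log(1/\delta)$ there is a set $T$ with $w(T)\le W$ such that every arrangement of at most $cW^2/\delta^3$ affine hyperplanes leaves a cell of diameter greater than $\delta$.

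(d) Every $T$ satisfies $\sup_{0<\delta<1}\delta^2m_*(T,\delta)\ge c(1+w(T)^2)$.

So the left inequality in (1) is true. The right one is false, and it becomes true and sharp with $\delta^3$ in place of $\delta^2$.

The main difficulty is in the lower bounds for general $T$. We must find a point of $T$ that satisfies many random inequalities exactly. Dvoretzky's theorem, used in [DMS, DS], only produces a point of the convex hull. The following result removes the need for convexity.

**Theorem 4 (capacity of an arbitrary set).** Let $A\subset B(0,1)$ with $w(A)>0$, and let $t_1,\dots,t_m\in\mathbb R$. Put $\chi(t)=(1+t)^2$ for $t\ge0$ and $\chi(t)=e^{-t^2/4}$ for $t<0$. Then
$$\mathbb P\big(\text{some }z\in A\text{ has }\langle g_i,z\rangle>t_i\text{ for all }i\big)\ge1-\frac{C\sum_i\chi(t_i)}{w(A)^2}.$$

For $A=\{\pm n^{-1/2}\}^n$ and $t_i=0$, this is the Gaussian form of the theorem that the binary perceptron has linear capacity [KR, T1]. The idea of adding one constraint at a time comes from Talagrand [T1]; see also [NS]. The potential function and the one-step estimate below are what make it work for every set.

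Section 8 applies our upper-bound method to the heavy-tailed model of [DM].

## 2. Tools

We use symmetrization, contraction, and the Sudakov, Sudakov–Fernique, Dudley and Šidák inequalities in their standard forms [LT]. We also use the following facts. Below, $\varepsilon_i$ are independent random signs.

**(F1) Gaussian concentration** [BLM]. If $f$ is $b$-Lipschitz, then $\mathbb Ee^{f(g)-\mathbb Ef(g)}\le e^{b^2/2}$ and $\mathbb P(f(g)-\mathbb Ef(g)>t)\le e^{-t^2/(2b^2)}$. Consequently, if $A=\bigcup_{j\le N}A_j$ lies in a ball of radius $R$, then $w(A)\le\max_jw(A_j)+CR\sqrt{\log N}$.

**(F2) Chaining.** Let $(Z_s)$ be a process and $(G_s)$ a centred Gaussian process on a finite set $S$. Suppose that $\mathbb P(|Z_s-Z_t|>\|G_s-G_t\|_{L^2}\sqrt u+u)\le2e^{-u}$ for all $s,t$ and $u>0$. Then
$$\mathbb E\max_{s,t}|Z_s-Z_t|\le C\big(\mathbb E\max_sG_s+\log|S|\big).$$
This is mixed-tail chaining [D, Theorem 3.5] combined with the majorizing measure theorem [T2].

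**(F3) Talagrand's inequality** [BLM, Chapter 12]. Let $Z=\sup_f\sum_{i\le m}f(X_i)$, where the $X_i$ are i.i.d. and each $f$ is centred, bounded by $1$, and of variance at most $\sigma^2$. Then $Z\le2\mathbb EZ+C(\sigma\sqrt{mu}+u)$ with probability at least $1-e^{-u}$.

**(F4) Bernoulli minoration** [T2, Chapter 5]. For finite $U\subset[0,1]^m$ put $b(U)=\mathbb E\max_{u\in U}\sum_i\varepsilon_iu_i$. If distinct points of $U$ are at Euclidean distance at least $a$, then $b(U)\ge c\min\{a\sqrt{\log|U|},a^2\}$.

**(F5) Hoffmann-Jørgensen's inequality** [LT, Proposition 6.8]. Let $X_i$ be independent symmetric random vectors of norm at most $1$ in a normed space. If $\mathbb P(\|\sum X_i\|>t)\le1/24$, then $\mathbb E\|\sum X_i\|\le C(t+1)$.

To *decompose at* a unit vector $v$ means to write $g=av+h$, where $h=Qg$ and $Q$ is the orthogonal projection onto $v^\perp$. Then $a$ and $h$ are independent and $\mathbb P(|a|\le t)\le t$. If $A\subset B(v,R)$, then
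$$QA\subset B(0,R),\qquad w(A)-R\le w(QA)\le w(A).\tag{2}$$

**Lemma 5 (change of scale).** For $R\ge r>0$,
$$\kappa(A,r/2)\le C\kappa(A,r),\qquad\kappa(A,R)\le C\kappa(A,r),\qquad\Lambda(T,r/2)\le C\Lambda(T,r).$$
Moreover, every $r$-separated $S\subset T$ has $\log|S|\le Cr\Lambda(T,r)$.

*Proof.* By Sudakov's inequality, an $(r/2)$-separated subset of $A\cap B(v,r)$, $v\in A$, has at most $\exp(Cw(A,r)^2/r^2)$ points. This gives the first inequality. By (F1), $w(A,R)\le w(A,r)+CR\sqrt{\log N(A,r)}$, which gives the second. The last assertion is Sudakov's inequality for $Y$, namely $r\log|S|\le CL(T,r)^2$.

For the third inequality, let $S\subset T$ be $(r/2)$-separated and let $S'\subset S$ be maximal $r$-separated. By the bounds just proved,
$$\log|S|\le\log|S'|+Cw(T,r)^2/r^2\le Cr\Lambda(T,r).$$
Comparing each point of $S$ with a nearest point of $S'$ gives
$$\mathbb E\max_SY\le\mathbb E\max_{S'}Y+\sqrt{r\log|S|}\le Cr\sqrt{\Lambda(T,r)}.$$
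Finally, $w(T,r/2)\le w(T,r)$. ∎

## 3. Proof of Theorem 4

By passing to a subset with at least half the width, we may assume that $A$ is finite. Put $\lambda=w(A)/8$, and let $h$ be an auxiliary standard Gaussian vector. For nonempty $S\subset A$ and $\mu\ge0$ define
$$\varphi_S(\mu)=\log\mathbb E\exp\big(\mu\max_{z\in S}\langle h,z\rangle\big),\qquad Z(S)=e^{\varphi_S(\lambda)},$$
and set $Z(\emptyset)=0$. The function $\varphi_S$ is convex. By Jensen's inequality and (F1),
$$\mu w(S)\le\varphi_S(\mu)\le\mu w(S)+\mu^2/2.\tag{3}$$
Call $S$ *large* if $Z(S)\ge e^{-\lambda^2}Z(A)$. By (3), a large set has $4\lambda\le w(S)\le8\lambda$.

Fix a large set $S$ and $t\in\mathbb R$. For a standard Gaussian vector $g$, let $H=\{z:\langle g,z\rangle>t\}$ and
$$\ell=\min\Big\{\lambda^2,\ \log\frac{Z(S)}{Z(S\cap H)}\Big\}.$$
We claim that
$$\mathbb E\ell\le C\chi(t).\tag{4}$$

**Step 1: tilting in the direction of $g$.** For $0<b\le2\lambda$ put
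$$\psi_b(g)=\log\mathbb E_h\exp\max_{z\in S}\big(\lambda\langle h,z\rangle+b\langle g,z\rangle\big)-\log Z(S).$$
This function is $b$-Lipschitz. Since $\lambda h+bg$ has the law of $\sqrt{\lambda^2+b^2}\,h$,
$$\log\mathbb Ee^{\psi_b}=\varphi_S\big(\sqrt{\lambda^2+b^2}\big)-\varphi_S(\lambda).$$
For $0<\mu\le3\lambda$, convexity and (3) give
$$4\lambda\le w(S)\le\varphi_S'(\mu)\le\frac{\varphi_S(2\mu)-\varphi_S(\mu)}{\mu}\le w(S)+2\mu\le16\lambda.$$
Also $\sqrt{\lambda^2+b^2}-\lambda$ lies between $b^2/(4\lambda)$ and $b^2/(2\lambda)$. Hence $b^2\le\log\mathbb Ee^{\psi_b}\le8b^2$. By (F1) and Jensen's inequality,
$$b^2/2\le\mathbb E\psi_b\le8b^2.$$
Therefore, for $b\le\lambda$, with probability at least $1-2e^{-b^2/32}$,
$$\psi_b(g)\ge b^2/4\quad\text{and}\quad\psi_{2b}(g)\le33b^2.\tag{5}$$

**Step 2: a tail bound for $\ell$.** Let $\max\{4,8t\}\le b\le\lambda$ and assume (5). Split $S$ into $S_-,S_0,S_+$ according to whether $\langle g,z\rangle$ lies in $(-\infty,b/8]$, $(b/8,33b]$ or $(33b,\infty)$. Then $S_0\subset H$, and on $S_+$ we have $b\langle g,z\rangle\le2b\langle g,z\rangle-33b^2$.

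The exponential of the maximum over $S$ is at most the sum of the corresponding terms for the three parts. Hence
$$e^{b^2/4}\le e^{\psi_b}\le e^{b^2/8}+e^{33b^2}\frac{Z(S_0)}{Z(S)}+e^{\psi_{2b}-33b^2}.$$
The last term is at most $1$, and $e^{b^2/4}-e^{b^2/8}-1\ge1$. So $Z(S\cap H)\ge e^{-33b^2}Z(S)$. We have shown that
$$\mathbb P(\ell>33b^2)\le2e^{-b^2/32}\qquad\text{for all }b\ge\max\{4,8t\},$$
the case $b>\lambda$ being trivial because $\ell\le\lambda^2$. Integration gives $\mathbb E\ell^2\le C(1+t_+)^4$. This proves (4) for $t\ge0$.

**Step 3: negative thresholds.** Reweight the law of $h$ by the density $\exp(\lambda\max_S\langle h,z\rangle)/Z(S)$, and let $\nu$ be the resulting law of the maximizing point. Then $Z(S\cap H)\ge\nu(H)Z(S)$.

For $t<0$, the variable $q=1-\nu(H)$ has $\mathbb Eq\le e^{-t^2/2}$. When $q\le1/2$ we have $\ell\le2q$. By the Cauchy–Schwarz and Markov inequalities,
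$$\mathbb E\ell\le2\mathbb Eq+(\mathbb E\ell^2)^{1/2}(2\mathbb Eq)^{1/2}\le Ce^{-t^2/4}.$$
This completes the proof of (4).

**Step 4: iteration.** Let $A_i$ be the set of points of $A$ that satisfy the first $i$ constraints. If $A_{i-1}$ is large, let $\ell_i$ be the above loss for $(A_{i-1},g_i,t_i)$. Otherwise let $\ell_i=0$. By independence and (4), $\mathbb E\ell_i\le C\chi(t_i)$.

If $A_m$ is empty, then some $A_i$ is not large, and so $\sum_i\ell_i\ge\lambda^2$. Markov's inequality finishes the proof. ∎

## 4. The upper bounds

As in [PV], we soften the sign function. The gain comes from softening each hyperplane at a scale equal to its own distance from the net point.

**Lemma 6.** Let $V\subset A\subset S^{n-1}$ satisfy $\log|V|\le mr$ and $w(A,r)^2\le mr^3$. With probability at least $1-e^{-mr}$,
$$d_m(x,v)\le C_1r\quad\text{for all }v\in V\text{ and }x\in A\cap B(v,r),$$
where $C_1$ is an absolute constant.

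*Proof.* We may assume $r\le1$. Fix $v\in V$ and decompose at $v$. For $x\in A\cap B(v,r)$ we have $\langle x,v\rangle\ge1/2$. So $\langle g,x\rangle\langle g,v\rangle\le0$ implies $|\langle h,x\rangle|\ge|a|/2$.

Let $\phi(t)=\min\{1,(4|t|-1)_+\}$. The indicator that $g$ separates $x$ from $v$ is at most
$$f_x(g)=\mathbf 1_{\{|a|\le r\}}+\mathbf 1_{\{|a|>r\}}\,\phi\big(\langle h,x\rangle/|a|\big)\in[0,1].$$
Moreover, $\mathbb Ef_x\le r+\mathbb P(|a|\le4|\langle h,x\rangle|)\le5r$.

Put $Z=\sup_x\sum_i(f_x(g_i)-\mathbb Ef_x)$. Symmetrization and contraction give
$$\mathbb EZ\le8\,\mathbb E\sup_x\sum_i\varepsilon_i\frac{\mathbf 1_{\{|a_i|>r\}}}{|a_i|}\langle h_i,x\rangle.\tag{6}$$
Condition on the $a_i$ and use (2). Since $\mathbb E\,a^{-2}\mathbf 1_{\{|a|>r\}}\le1/r$, the right side is at most
$$8w(A,r)\,\mathbb E\Big(\sum_ia_i^{-2}\mathbf 1_{\{|a_i|>r\}}\Big)^{1/2}\le8w(A,r)\sqrt{m/r}\le8mr.$$
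Apply (F3) with $\sigma^2=5r$ and $u=2mr$, and take a union bound over $V$. ∎

**Proof of Theorem 1(a).** Let $r=\epsilon\delta$ for a small absolute constant $\epsilon$. Let $V$ be a maximal $r$-separated subset of $T$. By Lemma 5, if the constant in the hypothesis is large enough in terms of $\epsilon$, then
$$\log|V|\le mr,\qquad w(T,r)^2\le mr^3,\qquad L(T,r)\le r\sqrt m.$$
By Lemma 6 and the triangle inequality, $D_m(T)\le D_m(V)+Cr$ with probability at least $1-e^{-mr}$.

Consider $Z_{x,y}=m(d_m(x,y)-d(x,y))$ on $V\times V$. The increment $Z_{x,y}-Z_{x',y'}$ is a sum of $m$ independent centred variables, each bounded by $2$ and of variance at most $d(x,x')+d(y,y')$. By Bernstein's inequality, (F2) applies to $cZ$ with $G_{x,y}=\sqrt m(Y_x+Y'_y)$, where $Y'$ is an independent copy of $Y$. Since $Z_{x,x}=0$,
$$m\,\mathbb ED_m(V)\le C\big(\sqrt m\,L(T,r)+\log|V|\big)\le Cmr.$$
Apply (F3) with $\sigma^2=\operatorname{diam}T$ and $u=mr^2/(r+\operatorname{diam}T)$. We obtain $D_m(T)\le Cr$ with probability at least $1-2e^{-u}$. This $C$ does not depend on $\epsilon$, so we may choose $\epsilon=1/C$. ∎

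**Proof of Theorem 2(a).** Fix $r=2^j\delta$, $j\ge0$, with $A=T^{(r)}$ nonempty. Let $\epsilon$ be a small absolute constant. By Lemma 5 we may assume $\kappa(A,\epsilon r)\le m\epsilon r$. Then Lemma 6 applies at scale $\epsilon r$ to a minimal $\epsilon r$-net $V$ of $A$.

By Chernoff's inequality and a union bound, with probability at least $1-2e^{-cmr}$ we have $d/2\le d_m\le2d$ on all pairs of $V$ at distance at least $r/2$.

If $x,y\in T$ and $r<|x-y|\le2r$, then both points lie in $A$. Replacing them by nearest net points changes $d_m(x,y)$ by at most $2C_1\epsilon r$. So, with probability at least $1-3e^{-cmr}$, all such pairs satisfy $cr\le d_m(x,y)\le Cr$.

Since $\kappa\ge1$, every scale under consideration has $mr\ge\max\{C,m\delta\}$, where $C$ is the constant in the hypothesis. Summing the failure probabilities over these dyadic scales proves the claim. ∎

## 5. Large cells

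There are two ways for a large cell to appear, one for each main term of $\kappa$. The first follows from Theorem 4.

**Lemma 7.** Let $y\in S^{n-1}$ and $A\subset S^{n-1}\cap B(y,R)$, with $w(A)\ge2R$. The probability that no point of $A$ has the same sign vector as $y$ is at most $CmR^3/w(A)^2$.

*Proof.* Decompose at $y$ and condition on the $a_i$. The vectors $h_i'=\operatorname{sign}(a_i)h_i$ are independent standard Gaussian vectors in $y^\perp$, and
$$\operatorname{sign}(a_i)\langle g_i,x\rangle=|a_i|\langle x,y\rangle+\langle h_i',x\rangle.$$
Set $t_i=-|a_i|/(2R)$ if $R\le1$, and $t_i=|a_i|/R$ if $R>1$. For $x\in A$, the displayed quantity is positive whenever $\langle h_i',Qx/R\rangle>t_i$. In both cases $\mathbb E\chi(t_i)\le CR$.

Apply Theorem 4 to $QA/R$, whose width is at least $w(A)/(2R)$ by (2), and average over the $a_i$. ∎

The second is a Sudakov-type minoration: among many well-spread short pairs, one escapes all the hyperplanes. Write $\varrho(x,y)=\min\{|x-y|,|x+y|\}$.

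**Lemma 8.** There is an absolute constant $K\ge3$ with the following property. Let $V\subset S^{n-1}$ be $Kr$-separated for $\varrho$, with $|V|=N\ge2$. For each $x\in V$ let $y_x$ be a unit vector with $|x-y_x|\le r$. Then the probability that every pair $(x,y_x)$ is separated by at least one of $g_1,\dots,g_m$ is at most $Cmr/\log N$.

*Proof.* Note that $r\le\sqrt2/K\le1/2$. Say that $g$ *cuts* $x$ if it separates $x$ from $y_x$. We first show that every $V_0\subset V$ of size $k\ge2$ satisfies
$$\mathbb P(g\text{ cuts every point of }V_0)\le Cr\exp\big(-c(\log k)^{1/3}\big).\tag{7}$$

*Choosing a scale.* Put $\rho_i=2^iKr$. Let $V_{i+1}$ be a maximal subset of $V_i$ that is $\rho_{i+1}$-separated for $\varrho$. Eventually $V_i$ is a single point. Since $\sum_{i\ge0}(i+1)^{-2}<2$, some $i$ has
$$\log\frac{|V_i|}{|V_{i+1}|}\ge\frac{\log k}{2(i+1)^2}.$$
Put $\rho=\rho_i$. By pigeonhole there are a set $E\subset V_i$ and a point $v\in E$ such that $\varrho(x,v)\le2\rho$ on $E$ and $J=|E|$ satisfies $\log J\ge\log k/(2(i+1)^2)$. In particular $J\ge2$.

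Changing the signs of both points of a pair does not affect cutting. So we may assume that $\alpha_x:=\langle x,v\rangle\ge0$ on $E$, and then $E\subset B(v,2\rho)$. Decompose at $v$.

We check that distinct $x,x'\in E$ have $\Delta:=|Qx-Qx'|\ge\rho/8$. We know that $|\alpha_x^2-\alpha_{x'}^2|\le2\Delta$. If $\rho\le1/2$, then $\alpha_x+\alpha_{x'}\ge1$, so $\rho^2\le5\Delta^2$. If $\rho>1/2$, then $\rho^2\le\Delta^2+2\Delta\le4\Delta$. Both cases give the claim.

*Proof of (7).* Put
$$\xi_x=|\langle h,x-y_x\rangle|,\qquad\xi=\max_{x\in E}\xi_x,\qquad\eta=\max_{x\in E}|\langle h,x\rangle|.$$
If $g$ cuts $x$, then $|\langle g,x\rangle|\le|\langle g,x-y_x\rangle|\le r|a|+\xi_x$. Suppose $g$ cuts all of $E$. Taking $x=v$ gives $|a|\le2\xi_v$, and then $\eta\le(1+r)|a|+\xi\le4\xi$. Integrating first in $a$ and using Cauchy–Schwarz,
$$\mathbb P(g\text{ cuts all of }E)\le\mathbb E\big[2\xi_v\mathbf 1_{\{\eta\le4\xi\}}\big]\le2r\,\mathbb P(\eta\le4\xi)^{1/2}.\tag{8}$$

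By Sudakov's inequality, $\mathbb E\eta\ge2s$, where $s=c\rho\sqrt{\log J}$. Since $\eta$ is $2\rho$-Lipschitz, (F1) gives $\mathbb P(\eta\le s)\le J^{-c}$. For $K$ large enough,
$$\mathbb P(4\xi\ge s)\le2Je^{-s^2/(32r^2)}\le2/J.$$
Thus the right side of (8) is at most $CrJ^{-c}$.

We can also apply (8) to a two-point subset of $E$ containing $v$. For that subset, both $\mathbb P(\eta\le\sqrt{\rho r})$ and $\mathbb P(4\xi\ge\sqrt{\rho r})$ are at most $C\sqrt{r/\rho}$. Hence the probability in (7) is at most
$$Cr\min\Big\{2^{-i/4},\ \exp\Big(-\frac{c\log k}{(i+1)^2}\Big)\Big\}.$$
Use the first bound if $i+1\ge(\log k)^{1/3}$ and the second otherwise. This proves (7).

*Iteration.* Let $S\subset V$ with $|S|\ge\sqrt N$, and let $S'$ be the set of points of $S$ not cut by $g$. Put
$$\ell=\min\{\tfrac12\log N,\ \log(|S|/|S'|)\}.$$
Each point is cut with probability at most $r$. Since $\min\{\ell,2\}\le3(1-|S'|/|S|)$, we have $\mathbb E\min\{\ell,2\}\le3r$.

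For $2\le u<\frac12\log N$, take a uniformly random subset of $S$ of size $k=\lfloor e^u/2\rfloor$, independent of $g$. If $\ell>u$, this subset misses $S'$ with probability at least $1/2$. So (7) gives $\mathbb P(\ell>u)\le Cre^{-cu^{1/3}}$. Altogether, $\mathbb E\ell\le Cr$.

Now expose $g_1,\dots,g_m$ in turn, and add up these losses as long as at least $\sqrt N$ points remain uncut. The sum has mean at most $Cmr$. If every point is eventually cut, the sum is at least $\frac12\log N$. Apply Markov's inequality. ∎

**Proof of Theorem 2(b).** Choose $r\ge2\delta$ such that $P=T^{(r)}$ satisfies $mr\le2c\,\kappa(P,r)$. We show that, with probability at least $0.99$, some cell has diameter greater than $r/2$.

If $mr\le0.01$, take any fixed pair at distance in $(r,2r]$. It is separated with probability at most $mr$, and we are done. So assume $mr>0.01$.

Let $V$ be a maximal subset of $P$ that is $2Kr$-separated for $\varrho$. Each $x\in V$ has a partner $y_x\in T$ with $r<|x-y_x|\le2r$. If $\log|V|\ge C_2mr$ for a suitable absolute constant $C_2$, then Lemma 8 finishes the proof.

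Otherwise put $R=4Kr$. The balls $B(\pm v,2Kr)$, $v\in V$, cover $P$, so $N(P,R)\le2|V|$. Hence $1+\log N(P,R)\le Cmr$. By Lemma 5, $\kappa(P,r)\le C\kappa(P,R)$. Therefore there is $x_0\in P$ such that $A=P\cap B(x_0,R)$ satisfies
$$w(A)^2\ge C_3R^2(1+mR),$$
where $C_3$ is as large as we wish if the constant $c$ in the hypothesis is small enough.

Choose $y_0\in T$ with $r<|x_0-y_0|\le2r$. Every point of $A$ is at distance more than $r/2$ from $x_0$ or from $y_0$. By (F1), for some $y\in\{x_0,y_0\}$ the set $A'=\{x\in A:|x-y|>r/2\}$ has
$$w(A')\ge w(A)-CR\ge w(A)/2.$$
Since $A'\subset B(y,2R)$, Lemma 7 shows that $A'$ meets the cell of $y$ with probability at least $0.99$. ∎

**Proof of Theorem 2(c).** By connectedness, $T^{(r)}=T$ for $r<\operatorname{diam}(T)/2$. So Lemma 5 gives $M(T,\delta)\ge M(T,2\delta)\ge c\kappa(T,\delta)/\delta$.

Conversely, $N(T^{(r)},r)\le N(T,r/2)$. Hence Lemma 5 gives $\kappa(T^{(r)},r)\le C\kappa(T,r)\le C\kappa(T,\delta)$ for $r\ge\delta$. The term $1$ in $\kappa$ can be dropped because $N(T,\delta)\ge2$. ∎

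**The two examples.** Both sets in the table are connected. For the second, moving mass to the largest coordinate joins any point to some $\pm e_j$, and these are joined to each other by $2$-sparse arcs.

For sparse vectors, insert the standard estimates $\log N(T,\delta)\asymp s\log(en/(s\delta))$ and $w(T,\delta)^2\le C\delta^2s\log(en/s)$.

For the second set, the standard entropy and width estimates for $\ell_1$-balls bound both $\delta^2\log N(T,\delta)$ and $w(T,\delta)^2$ by $Cs\log(en\delta^2/s)$. The width bound is attained. Indeed, $T\cap B(e_1,\delta)$ contains $\sqrt{1-\delta^2/4}\,e_1+z$ for every $\lfloor s/(2\delta^2)\rfloor$-sparse $z\perp e_1$ with $|z|=\delta/2$.

## 6. Proof of Theorem 1(b)

We need a known comparison between Gaussian and Bernoulli averages (cf. [T2, Chapter 5]), and include its short proof.

**Lemma 9.** Every finite $U\subset[0,1]^m$ satisfies $w(U)\le C(b(U)+\log|U|)$.

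*Proof.* Split each standard Gaussian coefficient $\gamma_i$ at a level $t$. By contraction, the parts $\gamma_i\mathbf 1_{\{|\gamma_i|\le t\}}$ contribute at most $t\,b(U)$.

The remainders $\zeta_i$ satisfy $\mathbb Ee^{s\zeta_i}\le e^{\eta^2s^2}$ for $|s|\le1$, where $\eta^2=\mathbb E(\cosh\zeta_i-1)$ tends to $0$ as $t\to\infty$. Hence, for $u,u'\in U$ and $p>0$,
$$\mathbb P\big(|\langle\zeta,u-u'\rangle|>2\eta|u-u'|\sqrt p+2p\big)\le2e^{-p}.$$
By (F2), $w(U)\le t\,b(U)+C\eta\,w(U)+C\log|U|$. Choose $t$ so that $C\eta\le1/2$. ∎

Assume $\mathbb P(D_m(T)\le\delta)\ge0.99$, and let $x_0\in T$ be the centre of the hemisphere.

**Step 1: $m\delta\ge1/2$.** Since $\delta\le c\operatorname{diam}T$, some $x\in T$ has $p=d(x,x_0)\in(\delta,1/2]$. If $m\delta<1/2$, the binomial variable $md_m(x,x_0)$ equals a single positive integer with probability at least $0.99$. This is impossible: for $p\le1/2$, Stirling's formula shows that such an atom has mass at most $0.6$.

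**Step 2: the local width.** Let $\delta\le r\le1/10$. We show that $w(T,r)^2\le Cmr^3$.

Fix $v\in T$, put $A=T\cap B(v,r)$, and decompose at $v$. Let $k=\lceil2mr\rceil\le4mr$. We have $\mathbb P(|a|\le10r)\ge4r$, and a binomial median is at least the integer part of the mean. So with probability at least $1/2$ there are $k$ indices with $|a_i|\le10r$.

Condition on such values of the $a_i$. Apply Theorem 4 to $QA/r$, with these $k$ vectors $-\operatorname{sign}(a_i)h_i$ and all thresholds equal to $10$. If $w(QA)^2\ge Ckr^2$, then with conditional probability at least $1/2$ some $x\in A$ is separated from $v$ by all $k$ hyperplanes. For this point,
$$d_m(x,v)-d(x,v)\ge2r-r/2>\delta.$$
This would happen with probability at least $1/4$, contrary to our assumption. Hence $w(QA)^2\le Cmr^3$. By (2) and Step 1, the same bound holds for $w(A)^2$.

**Step 3: the Brownian term.** Let $S\subset T$ be $K\delta$-separated, where $K\ge2\pi$ is an absolute constant chosen below. Put $S^+=S\cup\{x_0\}$.

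Apply (F5) to the difference of two independent copies of $m(d_m-d)$, in the supremum norm on $S^+\times S^+$. This difference exceeds $2m\delta$ with probability at most $0.02$. By Jensen's inequality and Step 1,
$$m\,\mathbb ED_m(S^+)\le Cm\delta.\tag{9}$$

For $x\in S$, let $u_x\in\{0,1\}^m$ record which hyperplanes separate $x$ from $x_0$. Put $U=\{u_x:x\in S\}$ and $p=\max_{x\in S}d(x,x_0)\le1/2$. Centring and desymmetrizing gives
$$\mathbb E\,b(U)\le2m\,\mathbb ED_m(S^+)+p\sqrt m.$$
A comparison of second and fourth moments gives $\sqrt{mp}\le C(1+\mathbb E|\mathrm{Bin}(m,p)-mp|)$. By (9) and Step 1, this is at most $Cm\delta$. Thus $\mathbb E\,b(U)\le Cm\delta$.

By Markov's inequality we can therefore fix a realization with
$$D_m(T)\le\delta\quad\text{and}\quad b(U)\le C_4m\delta,$$
where $C_4$ does not depend on $K$. In this realization, distinct $x,y\in S$ satisfy
$$|u_x-u_y|^2=md_m(x,y)\ge\frac m2d(x,y)\ge\frac{Km\delta}{2\pi}.\tag{10}$$
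Apply (F4) with $a^2=Km\delta/(2\pi)$. For $K$ large enough, $ca^2>C_4m\delta$. So the minimum in (F4) is its first term, and $\log|S|\le Cm\delta$.

Lemma 9 now gives $w(U)\le Cm\delta$. By (10) and the Sudakov–Fernique inequality,
$$\sqrt{m/2}\;\mathbb E\max_{x\in S}Y_x\le w(U)\le Cm\delta.$$
Hence $L(T,K\delta)^2\le Cm\delta^2$.

Together with Step 2 for $r=K\delta$, this gives $\Lambda(T,K\delta)\le Cm$. By Lemma 5, $\Lambda(T,\delta)\le Cm$. ∎

## 7. Proof of Theorem 3

**(a)** Let $S\subset T$ be $\delta$-separated. By Sudakov's inequality, $\log N(S,r)\le Cw(T)^2/\max\{r,\delta\}^2$. The canonical metric of $Y$ is equivalent to $|x-y|^{1/2}$, so Dudley's inequality gives
$$\mathbb E\max_SY\le C\int_0^1\frac{w(T)}{\max\{t^2,\delta\}}\,dt\le\frac{Cw(T)}{\sqrt\delta}.$$
Also $w(T,\delta)\le w(T)$. The claim follows, using Theorem 1(a).

**(b)** Put $\rho=30\delta$ and $n=\lfloor W^2/\rho^2\rfloor$. Let $T\subset S^n$ consist of the points
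$$x(z)=\big(\rho z/\sqrt n,\ \sqrt{1-\rho^2}\big),\qquad z\in\{\pm1\}^n.$$
Then $w(T)\le\rho\sqrt n\le W$. If $z,z'$ differ in a fraction $\theta$ of their coordinates, then
$$\tfrac2\pi\rho\sqrt\theta\le d(x(z),x(z'))\le\rho\sqrt\theta.\tag{11}$$

Let $f:T\to\{0,1\}^m$ have additive error at most $\delta$. View it as a function of a uniformly random $z$. After complementing coordinates, we may assume that $p_i=\mathbb P(f_i(z)=1)\le1/2$. Comparing two independent points gives
$$\sum_ip_i\le\sum_i2p_i(1-p_i)\le m(\rho+\delta)=31m\delta.$$
Put $\eta=1/900$. Call $i$ *heavy* if $p_i>2^{-1/\eta}$, and *light* otherwise. The number $k$ of heavy indices is at most $Cm\delta$.

Obtain $z'$ from $z$ by flipping each coordinate independently with probability $\eta$. The small-set expansion theorem [O, Chapter 9] states that $\mathbb P(f_i(z)=f_i(z')=1)\le p_i^{1/(1-\eta)}$. For light $i$ this is at most $p_i/2$, and so $\mathbb P(f_i(z)\ne f_i(z'))\ge p_i$. By (11),
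$$\sum_{i\text{ light}}p_i\le\mathbb E\|f(z)-f(z')\|_1\le m(\rho\sqrt\eta+\delta)=2m\delta.$$
Thus at least half of all $z$ have at most $4m\delta$ light coordinates of $f(z)$ equal to $1$.

If two such points agree on all heavy coordinates, their distance $d$ is at most $9\delta$. By (11), they then have $\theta\le1/4$. A Hamming ball of radius $n/4$ has measure at most $e^{-n/8}$, so $2^ke^{-n/8}\ge1/2$. Hence $m\ge cn/\delta\ge cW^2/\delta^3$.

**(c)** Put $n=\lfloor W^2/(4\delta^2)\rfloor$. A one-dimensional marginal of the uniform measure on $S^{n-1}$ has density at most $C\sqrt n$. Slabs have VC dimension $O(n)$, so for $N$ random points the expected supremum over slabs of the sampling error is at most $C\sqrt{n/N}$. Hence there is $V\subset S^{n-1}$ of size $\lceil n/\delta^2\rceil$ such that, for all $t\ge0$, every slab of width $t/\sqrt n$ contains at most a fraction $C(t+\delta)$ of $V$.

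Let $\alpha=\sqrt{1-\delta^2}$ and
$$T=\{\alpha v+\delta u:\ v\in V,\ u\perp v,\ |u|=1\}.$$
By the assumption on $W$, we have $w(T)\le\sqrt{2\log|V|}+\delta\sqrt n\le W$.

Consider hyperplanes $\langle a_i,x\rangle=b_i$, $i\le m$, with $|a_i|=1$. Put $s_i(v)=\sqrt n\,|\alpha\langle a_i,v\rangle-b_i|/\delta$. The fraction of $v\in V$ with $s_i(v)\le s$ is at most $C\delta(1+s)$. By averaging, some $v\in V$ has
$$\sum_ie^{-s_i(v)^2/32}\le Cm\delta.$$
Fix this $v$. If $m\le cW^2/\delta^3$, the sum is at most $\epsilon n$, with $\epsilon$ as small as we wish.

As in [CMY], we handle the nearest hyperplanes by passing to a kernel. The set $I=\{i:s_i\le8\}$ has at most $e^2\epsilon n$ elements. So the subspace orthogonal to $v$ and to all $a_i$, $i\in I$, has dimension at least $n/2$. Let $G$ be a standard Gaussian vector in this subspace. By Šidák's inequality,
$$\mathbb P\big(|\langle a_i,G\rangle|<s_i/4\text{ for all }i\notin I\big)\ge\prod_{i\notin I}\big(1-e^{-s_i^2/32}\big)\ge e^{-2\epsilon n}.$$
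On the other hand, $\mathbb P(|G|\le\sqrt n/4)\le e^{-cn}$. For small $\epsilon$, some $G$ therefore satisfies all these inequalities and has $|G|>\sqrt n/4$.

Put $u=G/|G|$. For every $i$, either $\langle a_i,u\rangle=0$ or $\delta|\langle a_i,u\rangle|<|\alpha\langle a_i,v\rangle-b_i|$. So the points $\alpha v\pm\delta u$ lie in one cell, at distance $2\delta$.

**(d)** Let $\Gamma$ be the supremum, and note that $\Gamma\ge1$. Take an embedding with error $\delta$ and $m\le\Gamma/\delta^2$. For $v\in T$, it maps any $4\delta$-separated subset of $T\cap B(v,8\delta)$ injectively into a Hamming ball of radius $5\delta m$. Counting the points of that ball gives
$$\log N(T,4\delta)\le\log N(T,8\delta)+C\Gamma\delta^{-1}\log(e/\delta).$$
Iterating, $\log N(T,r)\le C\Gamma r^{-1}\log(8/r)$ for $0<r\le2$. Dudley's integral then converges and gives $w(T)\le C\sqrt\Gamma$. ∎

## 8. Heavy-tailed hyperplanes

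We return to the model of [DM]. Let $X$ be a symmetric isotropic random vector with $|z|\le\beta\,\mathbb E|\langle X,z\rangle|$ for all $z$. Let $T\subset B(0,R)$ and $\lambda\ge4\beta R$. Let $X_i$ be independent copies of $X$, and let $\tau_i$ be independent uniform shifts in $[-\lambda,\lambda]$.

In this section $d_m(x,y)$ is the fraction of the hyperplanes $\langle X_i,\cdot\rangle+\tau_i=0$ that separate $x$ and $y$. Put
$$e_k(r)=\sup_{v\in T}\ \mathbb E\sup_{x\in T\cap B(v,r)}\frac1{\sqrt k}\sum_{i\le k}\langle X_i,x-v\rangle.$$

**Theorem 10.** There are constants $c,C$, depending only on $\beta$, with the following property. Let $0<\delta\le2R$ and $r=c\delta$, and suppose that
$$m\ge C\Big(\frac\lambda\delta\big(1+\log N(T,r)\big)+\frac{\lambda}{\delta^3}\max_{mr/\lambda\le k\le m}e_k(r)^2\Big).$$
Then, with probability at least $1-3e^{-cm\delta/\lambda}$,
$$c|x-y|\le\lambda d_m(x,y)\le C|x-y|\quad\text{for all }x,y\in T\text{ with }|x-y|\ge\delta.$$

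In comparison, [DM, Theorem 2.2] uses a net at scale $\delta^2/\lambda$. Its upper estimate loses a factor $\lambda/\delta$ and assumes metric convexity. For subgaussian $X$, the quantity $e_k(r)$ is at most a constant times $w(T,r)$, so Theorem 10 also removes the logarithmic losses in [DM, Theorem 2.3].

*Proof.* Rescale so that $\lambda=1$. Write $e_*$ for the maximum of $e_k(r)$ over the stated range. We may assume $mr\ge1$.

Repeat the proof of Lemma 6 with $a=\langle X,v\rangle+\tau$, and with $\langle X,x-v\rangle$ in place of $\langle h,x\rangle$. Since $\mathbb P(|a|\le t\mid X)\le t$, only the estimate of the right side of (6) changes.

Split that sum according to $s<|a_i|\le2s$, for $s=r,2r,4r,\dots$. Given the $X_i$, these events are independent over $i$, each with probability at most $p=\min\{s,1\}$. Put $E_j=\mathbb E\sup_x\sum_{i\le j}\langle X_i,x-v\rangle$. By contraction and symmetry, the part at scale $s$ contributes at most $8s^{-1}\mathbb E[E_J]$, where $J\sim\mathrm{Bin}(m,p)$.

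The sequence $E_j$ is nondecreasing and subadditive. With $k=\lceil pm\rceil$ it follows that $\mathbb E[E_J]\le2E_k\le Ce_*\sqrt{sm}$. Summing over $s$ bounds the right side of (6) by $Ce_*\sqrt{m/r}\le mr$. So the conclusion of Lemma 6 holds for a minimal $r$-net of $T$.

One hyperplane separates $x$ and $y$ with probability at most $|x-y|/2$. By the Cauchy–Schwarz and Chebyshev inequalities, this probability is at least
$$\tfrac12\mathbb E|\langle X,x-y\rangle|\mathbf 1_{\{|\langle X,x\rangle|\le1,\ |\langle X,y\rangle|\le1\}}\ge\tfrac12|x-y|\big(\beta^{-1}-\sqrt2R\big)\ge\frac{|x-y|}{4\beta}.$$
Apply Chernoff's inequality to all pairs of net points at distance at least $\delta/2$, and pass from the net to $T$ as in the proof of Theorem 2(a). ∎
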